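\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\operatorname{GL}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Height-respecting quasi-isometries]{Height-respecting quasi-isometries of solvable Lie groups and the classification of nilpotent-by-cyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that two completely solvable Lie groups related by a height-respecting quasi-isometry are isomorphic modulo the commutator subgroups of their hypercenters. Neither unimodularity nor any condition on the nilradical is assumed, and it is enough that the quasi-isometry respect the modular function. As a consequence we classify up to quasi-isometry the finitely presented nilpotent-by-cyclic groups whose Lie model has abelian hypercenter. This answers a problem of Farb and Mosher for those groups. With no condition on the hypercenter the statement would contain the quasi-isometric classification of nilpotent groups, which we do not prove.
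\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

{\bf Motivation.}
A simply connected solvable Lie group is \emph{completely solvable} if all its adjoint operators have real spectrum. Cornulier conjectured that quasi-isometric completely solvable groups are isomorphic \cite[Conjecture 19.113]{C18}. The most successful approach to questions of this kind, due to Farb--Mosher \cite{FM00a} and Eskin--Fisher--Whyte \cite{EFW07}, has two parts.
\begin{enumerate}
\item Prove that quasi-isometries respect a height function.
\item Extract algebraic information from a quasi-isometry that does so.
\end{enumerate}
For unimodular groups the first part was recently settled by OpenAI \cite{O26}. For proper ascending HNN extensions of nilpotent groups it comes from coarse topology \cite{FM00a}. The second part has been treated one family at a time: abelian nilradicals in \cite{FM00a,D10}, Carnot groups in \cite{P89}, and Carnot-by-Carnot groups by Dymarz, Fisher and Xie \cite{DFX}. Each new family has needed a finer description of the biLipschitz maps of its boundary.

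Here we carry out the second part for all completely solvable groups at once, up to an ambiguity of nilpotent origin. This is Theorem \ref{main}. Its chief application is Theorem \ref{hnn}, on nilpotent-by-cyclic groups.

\medskip
{\bf Height-respecting quasi-isometries.}
All Lie groups carry left invariant Riemannian metrics. For a completely solvable group $G$, let $N_G$ be the nilradical. The quotient map $\pi_G:G\to W_G=G/N_G$ onto a vector group is the \emph{height}. The \emph{hypercenter} $Z_G$ is the connected subgroup whose Lie algebra is the last term of the upper central series of $\mathfrak g$. It is trivial when $G$ has trivial center.

\begin{definition}
A quasi-isometry $F:G\to H$ is \emph{height-respecting} if $\pi_H\circ F-\ell\circ\pi_G$ is bounded for some linear isomorphism $\ell:W_G\to W_H$.
\end{definition}

\begin{theorem}\label{main}
Let $G$ and $H$ be completely solvable groups. If there is a height-respecting quasi-isometry $G\to H$, then
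$$G/[Z_G,Z_G]\cong H/[Z_H,Z_H].$$
If moreover $Z_G$ is abelian, then $G\cong H$.
\end{theorem}

The height space may have any dimension, and the weights may have any signs and resonances. Jordan blocks and non-abelian Cartan subgroups are allowed. The theorem applies wherever part (1) is known, for instance to Heintze groups that are not of Carnot type \cite{CP17} and to non-unimodular SOL-like groups \cite{F26}. Compare \cite[Theorems 1.8 and 1.9]{DFX} and the invariants in \cite{KLN}.

The hypothesis can be reduced to a condition on a single function. Put $\delta_G(g)=\log\det\Ad(g)$. Up to sign this is the logarithm of the modular function.

\begin{theorem}\label{modular}
Let $F:G\to H$ be a quasi-isometry of completely solvable groups. Assume one of the following.
\begin{enumerate}
\item The function $\delta_H\circ F-\delta_G$ is bounded.
\item Both groups are non-unimodular, and $F$ maps each coset of $\ker\delta_G$ to within uniformly bounded Hausdorff distance of a coset of $\ker\delta_H$.
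\end{enumerate}
Then $F$ is height-respecting, so the conclusions of Theorem \ref{main} hold.
\end{theorem}

The proof of Theorem \ref{modular} is a reduction to the height theorem of \cite{O26}, which is the case $\delta_G=\delta_H=0$.

\medskip
{\bf Attaching a tree.}
For $d\geq2$ let $T_d$ be the regular tree of degree $d+1$ with edges of length $\log d$. Fix a function $h:T_d\to\R$ that at each vertex increases at unit speed along $d$ edges and decreases at unit speed along the remaining one. For a non-unimodular completely solvable group $G$ put
$$X(G,d)=\{(g,v)\in G\times T_d:\ \delta_G(g)=h(v)\}.$$
Over each monotone line of $T_d$ lies a copy of $G$, called a \emph{sheet}. We give $X(G,d)$ the path metric determined by the sheets. When $G$ is the affine group of the line, this is the usual model space of the Baumslag--Solitar group $BS(1,d)$. After a tree is attached, no assumption on the quasi-isometry is needed.

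\begin{theorem}\label{tree}
Let $G,H$ be non-unimodular completely solvable groups and let $d,e\geq 2$. If $X(G,d)$ and $X(H,e)$ are quasi-isometric, then $d$ and $e$ have a common power and $G/[Z_G,Z_G]\cong H/[Z_H,Z_H]$. If $Z_G$ is abelian, the two spaces are quasi-isometric if and only if $G\cong H$ and $d,e$ have a common power.
\end{theorem}

Here a common power means $d^k=e^l$ with $k,l\geq1$.

\medskip
{\bf Classification of nilpotent-by-cyclic groups.}
Let $\Lambda$ be a lattice in a completely solvable group $K$. For example, $\Lambda$ may be any finitely generated torsion-free nilpotent group. Let $\phi$ be an injective endomorphism of $\Lambda$, and put
$$\Gamma_\phi=\langle\Lambda,t\mid t\lambda t^{-1}=\phi(\lambda)\rangle,\qquad d_\phi=[\Lambda:\phi(\Lambda)].$$
By \cite{BS78}, every finitely presented group with a nilpotent normal subgroup and infinite cyclic quotient has this form modulo a finite normal subgroup.

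The map $\phi$ extends to an automorphism of $K$, by Malcev's theorem in the nilpotent case and by \cite{S57} in general. The real Jordan decomposition gives $\phi=\phi_e\,e^{D}$. Here $\phi_e$ lies in a compact group of automorphisms, and $D$ is a derivation with real spectrum that commutes with $\phi_e$. The \emph{Lie model} of $\Gamma_\phi$ is the completely solvable group
$$G_\phi=K\rtimes_D\R.$$

\begin{theorem}\label{hnn}
If $\Gamma_\phi$ and $\Gamma_\psi$ are quasi-isometric, then $d_\phi$ and $d_\psi$ have a common power, and the Lie models are isomorphic modulo the commutator subgroups of their hypercenters. If $G_\phi$ has abelian hypercenter, the following are equivalent:
\begin{enumerate}
\item $\Gamma_\phi$ and $\Gamma_\psi$ are quasi-isometric;
\item $G_\phi\cong G_\psi$, and $d_\phi,d_\psi$ have a common power.
\end{enumerate}
\end{theorem}

Suppose $K$ is nilpotent and $G_\phi$ is not. Then the hypercenter corresponds to the largest $D$-invariant ideal of $\mathfrak k$ on which $D$ is nilpotent. It is trivial if $\phi$ has no eigenvalue of modulus one on the center of $\mathfrak k$, and it is abelian if $K$ is abelian. For abelian $K$ and $d_\phi\geq2$, condition (2) says that positive powers of $\phi$ and $\psi$ have the same absolute Jordan form. We thus recover the classification of Farb and Mosher \cite{FM00a}.

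The nilpotent-by-cyclic problem was posed in \cite{FM00b}. The closest earlier work that we know is by Ahlin \cite{A05}. She showed that the quasi-isometry type of $\Lambda$ is an invariant, and found a Jordan form invariant when $K$ is a Carnot group. Appendix \ref{examples} gives infinitely many quasi-isometry classes with the same index, the same Jordan form and the same associated Carnot algebra. When both vertex groups are nilpotent and $d_\phi\geq2$, our proof does not use \cite{O26}.

\medskip
{\bf What is not proved.}
These results fall short of Cornulier's conjecture in two ways. First, we do not show that an arbitrary pair of quasi-isometric non-unimodular groups admits a quasi-isometry as in Theorem \ref{modular}. Second, we lose the commutator subgroup of the hypercenter. Removing that loss from Theorem \ref{main}, \ref{tree} or \ref{hnn} would prove that quasi-isometric nilpotent groups have isomorphic real Malcev completions, as one sees by taking direct products. That problem is open; see \cite{MST26} for recent work.

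\medskip
{\bf Structure of the paper.}
Section \ref{outline} sketches the proof of Theorem \ref{main}, and Section \ref{prelim} contains background. In Section \ref{applications} we deduce Theorems \ref{modular}, \ref{tree} and \ref{hnn} from Theorem \ref{main}. The proof of Theorem \ref{main} occupies Sections \ref{cocycle}--\ref{finish}.

\section{Outline of the main theorem}\label{outline}

We never describe an individual quasi-isometry, and we use no boundaries.

\medskip
{\bf The cocycle (Section \ref{cocycle}).}
Following Shalom \cite{Sh04}, we replace $F$ by a cocycle $c:G\times\mathcal X\to H$ over an ergodic probability measure preserving action. Let $A\subset N_H$ be a connected normal subgroup of least dimension such that, after a bounded change of gauge, $c$ is a homomorphism modulo $A$. The goal is the inclusion $[A,A]\subset[Z_H,Z_H]$.

\medskip
{\bf Means along fibers (Section \ref{means}).}
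Suppose that $c$ carries a normal subgroup $B$ of $G$ coarsely onto a normal subgroup $I\subset A$. Averaging along $B$ gives an equivariant family of linear isomorphisms between the abelianizations of $B$ and $I$. Recurrence and the minimality of $A$ then force $A$ to act trivially on $I/[I,I]$. This is an averaged form of \cite[Lemma 5.1]{DFX}, where the maps on the fibers are assumed to be automorphisms. The recurrence argument is the one familiar from the Borel density theorem; see \cite{Z84}.

\medskip
{\bf Descent (Section \ref{descent}).}
If $I$ is not contained in the hypercenter, some element expands $I/[I,I]$. We show that the most expanded coordinate of the cocycle is a homomorphism on $B$, up to a bounded coboundary. This produces a new preserved pair, of codimension one in the old one.

\medskip
{\bf Averaging (Section \ref{finish}).}
The preceding two steps show that a descent does not change the commutator subgroup of $I$. Starting at $I=A$, we arrive inside the hypercenter with the same commutator subgroup. Modulo $[A,A]$ the cocycle takes values in affine spaces, and its integral is the required isomorphism. This integral plays the role that Day's fixed point theorem has in \cite{DX16,DFX}.

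\section{Preliminaries}\label{prelim}

\subsection{Completely solvable groups}
The Lie algebra of a group is denoted by the corresponding gothic letter. We write $I^2=[I,I]$ and $\mathfrak i^2=[\mathfrak i,\mathfrak i]$.

We use the following standard facts about a completely solvable group $G$. Its exponential map is a diffeomorphism. Connected subgroups are closed and simply connected, and a proper one is never cocompact. The quotient by a connected normal subgroup is completely solvable, and the quotient map has a continuous section. The nilradical $\mathfrak n_G$ is the common kernel of the diagonal characters of the adjoint representation. The intrinsic metric on a connected subgroup is coarsely equivalent to the induced one, and a coarse equivalence between geodesic spaces is a quasi-isometry.

By Engel's theorem, $\mathfrak z_G$ is the largest ideal on which $\mathfrak g$ acts by nilpotent operators. Let $\mathfrak i\subset\mathfrak n_G$ be an ideal. The successive quotients of its lower central series are quotients of tensor powers of $\mathfrak i/\mathfrak i^2$. Hence
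\begin{equation}\label{hyper}
\mathfrak i\subset\mathfrak z_G\iff G\text{ acts unipotently on }\mathfrak i/\mathfrak i^2.
\end{equation}

\subsection{Nilpotent groups}
In this subsection $B$ and $I$ are simply connected nilpotent Lie groups. We identify $I/I^2$ with $\mathfrak i/\mathfrak i^2$, give it the quotient norm, and denote projection to it by a bar.

\begin{theorem}[Pansu \cite{P83,P89}]\label{pansu}
The asymptotic cone of $I$ is the Carnot group associated with the lower central series of $\mathfrak i$, with a Carnot--Carath\'eodory metric. If $B$ and $I$ are quasi-isometric, their associated graded Lie algebras are isomorphic.
\end{theorem}

\begin{lemma}\label{drift}
Let $(y_n)$ be a sequence in $I$ such that $d(y_n,y_{n+1})$ is bounded and $\bar y_n/n\to v$. Then $\limsup d(1,y_n)/n\leq|v|$.
\end{lemma}

\begin{proof}
Rescale the broken path through $y_0,\dots,y_n$ by $1/n$. These paths are uniformly Lipschitz. They subconverge to Lipschitz curves in the asymptotic cone whose projection to the first layer is $t\mapsto tv$, $0\leq t\leq1$. A Lipschitz curve in a Carnot group is horizontal, and has the same length as this projection.
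\end{proof}

\begin{theorem}[Guichardet \cite{G72}; see also \cite{Sh04}]\label{guichardet}
Consider a continuous unitary representation of $B$ without nonzero invariant vectors. Every continuous cocycle $\beta$ for it is a locally uniform limit of coboundaries.
\end{theorem}

If $\beta(\exp X)$ is within $\epsilon$ of the value of a coboundary, then $\|\beta(\exp nX)\|\leq n\epsilon+O(1)$. So in the situation of Theorem \ref{guichardet},
\begin{equation}\label{sublinear}
\|\beta(\exp tX)\|=o(|t|)\qquad\text{as }|t|\to\infty,\text{ for each }X\in\mathfrak b.
\end{equation}

The next lemma is a form of the Mautner phenomenon, with the usual proof.

\begin{lemma}\label{mautner}
Let $q:B\to[0,\infty)$ be continuous, with $q(1)=0$, $q(b^{-1})=q(b)$ and $q(bb')\leq q(b)+q(b')$. Then the identity component $L$ of the closed subgroup $\{q=0\}$ is normal in $B$.
\end{lemma}

\begin{proof}
Let $\mathfrak p$ be the normalizer of $\mathfrak l$, and suppose $\mathfrak p\neq\mathfrak b$. By nilpotence some $Y\notin\mathfrak p$ normalizes $\mathfrak p$. Choose $X\in\mathfrak l$ with $[Y,X]\notin\mathfrak l$. For $s\in\R$ and $\epsilon>0$, the element
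$$p_\epsilon=\exp(\epsilon Y)\exp(sX/\epsilon)\exp(-\epsilon Y)=\exp\big(s\epsilon^{-1}e^{\epsilon\ad Y}X\big)$$
lies in $P$, and $q(p_\epsilon)\leq2q(\exp\epsilon Y)$. As $\epsilon\to0$, its image in $P/L$ converges to the image of $\exp(s[Y,X])$. Since $q$ descends to a continuous function on $P/L$, we get $q(\exp s[Y,X])=0$ for all $s$. Thus $[Y,X]\in\mathfrak l$, a contradiction.
\end{proof}

\subsection{Recurrence}

\begin{lemma}\label{recurrence}
Let $S$ be a measure preserving transformation of a probability space. Let $\Theta$ be a linear map of a finite dimensional real vector space whose eigenvalues are all real and positive. If $f$ is measurable and $f\circ S=\Theta f$ almost everywhere, then $f\circ S=f$ almost everywhere.
\end{lemma}

\begin{proof}
By Poincar\'e recurrence, for almost every $x$ the vector $v=f(x)$ satisfies $\Theta^{n_j}v\to v$ for some $n_j\to\infty$. Hence $v$ has no component in a generalized eigenspace with eigenvalue different from $1$. Then $\Theta^nv$ is a polynomial in $n$. It is bounded along $(n_j)$, so it is constant.
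\end{proof}

\subsection{Three geometric theorems}
The following results are used only in Section \ref{applications}.

\begin{theorem}[OpenAI {\cite[Theorem 1.3]{O26}}]\label{height}
Let $G$ be a unimodular completely solvable group and $F$ a self quasi-isometry of $G$. Then $\pi_G\circ F-\ell\circ\pi_G$ is bounded for some $\ell\in\GL(W_G)$.
\end{theorem}

To describe the fibration of $X=X(G,d)$, put $K=\ker\delta_G$. This is a unimodular completely solvable group. The quasi-isometry type of $X$ does not depend on the metric on $G$. We may therefore assume that there is a unit vector $a\perp\mathfrak k$ with $\delta_G(\exp a)=1$. We write $(k,v)$ for the point $(k\exp(h(v)a),v)$. This identifies $X$ with $K\times T_d$, and each $\{k\}\times T_d$ is isometrically embedded. The \emph{fibers} are the sets $X_v=K\times\{v\}$.

The space $X$ is contractible and has a cocompact isometry group. It is a metric fibration over a bushy tree, with contractible manifold fibers, in the sense of \cite[Section 7]{FM00a}. (The slabs over the edges have bounded geometry and are triangulated accordingly.) Compactly supported cohomology is a quasi-isometry invariant of such spaces, so quasi-isometric ones have the same dimension. The theorem of Farb and Mosher on metric fibrations gives the following.

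\begin{theorem}[{\cite[Theorem 7.7]{FM00a}}]\label{fibers}
Let $d,e\geq2$. A quasi-isometry $X(G,d)\to X(H,e)$ maps every fiber to within uniformly bounded Hausdorff distance of a fiber.
\end{theorem}

Let $\omega$ be the end of $T_d$ along which $h\to-\infty$. On $\Q_d=\partial T_d\setminus\{\omega\}$ use the metric $e^{-h(\zeta\wedge\zeta')}$, where $\zeta\wedge\zeta'$ is the center of the ideal triangle $(\omega,\zeta,\zeta')$.

\begin{theorem}[Cooper, appendix to \cite{FM98}]\label{cooper}
If $\Q_d$ and $\Q_e$ are biLipschitz equivalent, then $d$ and $e$ have a common power.
\end{theorem}

\section{Quasi-isometric classification}\label{applications}

In this section we assume Theorem \ref{main}.

\subsection{Fiber-preserving maps respect the modular function}
It is convenient to allow $d=1$, with $T_1=\R$, $h=\mathrm{id}$ and $X(G,1)=G$.

\begin{lemma}\label{density}
Let $G,H$ be non-unimodular and let $d,e\geq1$. Let $F:X(G,d)\to X(H,e)$ be a quasi-isometry that maps each fiber $X_v$ to within uniformly bounded Hausdorff distance of a fiber $X'_{f(v)}$. Then $f:T_d\to T_e$ is a quasi-isometry, and $h(f(v))-h(v)$ is bounded.
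\end{lemma}

\begin{proof}
The Hausdorff distance between two fibers equals the distance between their images in the tree. This gives the first assertion.

Put $K'=\ker\delta_H$. After a bounded change we may write $F(k,v)=(\varphi_v(k),f(v))$ with each $\varphi_v$ Borel. The maps $X_v\to X'_{f(v)}$ are then quasi-isometries for the intrinsic metrics, with constants independent of $v$.

A \emph{F{\o}lner sequence} in $K$ will mean a sequence of bounded Borel sets $E_n$ such that, for each $r$, the set of points within distance $r$ of both $E_n$ and its complement has measure $o(|E_n|)$. Such sequences exist in $K$ and $K'$, since these groups are amenable and unimodular.

Left translation by $\exp(-h(v)a)$ identifies $X_v$ isometrically with $K$. It follows that the Riemannian measure on $X_v$ is $e^{-h(v)}dk$. Let $S_v\subset K$ be such that $S_v\times\{v\}$ is a maximal $1$-separated subset of $X_v$. For any F{\o}lner sequence,
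\begin{equation}\label{count1}
\#(S_v\cap E_n)\asymp e^{-h(v)}|E_n|.
\end{equation}
Here and below, $\asymp$ holds for all $n$ beyond a threshold depending on $v$, with multiplicative constants independent of $v$.

The image of $S_v\times\{v\}$ is coarsely dense in $X'_{f(v)}$ and has boundedly many points, counted with multiplicity, in each unit ball. Both bounds are independent of $v$. So for a F{\o}lner sequence $E'_n$ in $K'$,
\begin{equation}\label{count2}
\#\{s\in S_v:\varphi_v(s)\in E_n'\}\asymp e^{-h(f(v))}|E'_n|.
\end{equation}

Fix $o\in T_d$ and take $E_n=\varphi_o^{-1}(E_n')$. Since $\varphi_o:K\to K'$ is a quasi-isometry, this is a F{\o}lner sequence. The points $(k,v)$ and $(k,o)$ are at distance $d(v,o)$ for every $k$, so $\varphi_v$ and $\varphi_o$ are a finite distance apart. Hence the left sides of \eqref{count1} and \eqref{count2} differ by $o(|E_n'|)$, and
$$e^{h(f(v))-h(v)}\asymp|E_n'|/|E_n|.$$
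Comparing this with the same estimate at $o$, for one large $n$, proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{modular}}
By Lemma \ref{density} with $d=e=1$, hypothesis (2) implies hypothesis (1). So assume (1).

Let $G^\#=\R\rtimes G$, where $g$ acts on $\R$ by multiplication by $e^{-\delta_G(g)}$. This group is completely solvable and unimodular. Since $\delta_G$ is a sum of diagonal characters of $G$, the height of $G^\#$ is $(y,g)\mapsto\pi_G(g)$. A left invariant metric on $G^\#$ is
$$e^{2\delta_G(g)}dy^2+ds_G^2.$$
Define $H^\#$ in the same way.

Put $F^\#(y,g)=(y,F(g))$. If $(y,g)$ and $(y',g')$ are at distance at most $1$, then $d(g,g')\leq1$ and $|y-y'|\leq Ce^{-\delta_G(g)}$. By (1), their images are at bounded distance. The same argument applies to the map $\bar F^\#$ built from a coarse inverse $\bar F$ of $F$. Hence $F^\#$ is a quasi-isometry, with coarse inverse $\bar F^\#$.

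Apply Theorem \ref{height} to the self quasi-isometry
$$(p,p')\mapsto(\bar F^\#(p'),F^\#(p))$$
of $G^\#\times H^\#$, and let one variable vary at a time. We obtain linear maps $\ell,\bar\ell$ such that $\pi_HF-\ell\pi_G$ and $\pi_G\bar F-\bar\ell\pi_H$ are bounded. The maps $\ell$ and $\bar\ell$ are inverse to each other because $F$ and $\bar F$ are coarse inverses. \qed

\medskip
If $\ker\delta_G$ and $\ker\delta_H$ are nilpotent and both groups are non-unimodular, these kernels are the nilradicals. Then (1) already says that $F$ is height-respecting, and Theorem \ref{height} is not needed.

\subsection{Proof of Theorem \ref{tree}}
Let $F:X(G,d)\to X(H,e)$ be a quasi-isometry. By Theorem \ref{fibers} and Lemma \ref{density}, it covers a quasi-isometry $f:T_d\to T_e$ that preserves $h$ up to bounded error.

The boundary map of $f$ must send $\omega$ to the corresponding end of $T_e$. A quasi-isometry of trees coarsely preserves centers of ideal triangles. So $f$ induces a biLipschitz map $\Q_d\to\Q_e$, and Theorem \ref{cooper} shows that $d$ and $e$ have a common power.

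The image under $f$ of a monotone line is at bounded Hausdorff distance from a monotone line. Hence $F$ maps a sheet to within bounded Hausdorff distance of a sheet. Sheets are isometrically embedded, because the projection $X(G,d)\to G$ is $1$-Lipschitz. We obtain a quasi-isometry $G\to H$ that satisfies hypothesis (1) of Theorem \ref{modular}. This proves the stated necessary conditions.

For the converse, an isomorphism $G\to H$ carries $\delta_G$ to $\delta_H$. It is therefore enough to compare $X(G,d)$ with $X(G,d^k)$. Identify the vertices of $T_{d^k}$ with the vertices of $T_d$ in every $k$-th level, and map each edge onto the corresponding monotone path. This map preserves $h$. The induced map $X(G,d^k)\to X(G,d)$ is onto and $1$-Lipschitz, and preimages of unit balls have uniformly bounded diameter. So it is a quasi-isometry. \qed

\subsection{Proof of Theorem \ref{hnn}}
Write $G=G_\phi$ and $d=d_\phi$. Let $s\in G$ be the element $1$ of the factor $\R$, so that conjugation by $s$ acts on $K$ as $e^D$. The group $K$ is unimodular since it has a lattice, and $\det e^D=|\det\phi|=d$. Thus $\delta_G$ vanishes on $K$ and $\delta_G(s)=\log d$.

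Extend $\phi_e$ to an automorphism of $G$ fixing the factor $\R$, and choose the metric on $G$ to be $\phi_e$-invariant. Let $\Lambda$ act on $G$ by left translations, and let $t$ act by $g\mapsto s\,\phi_e(g)$. This defines an isometric action of $\Gamma_\phi$ on $G$.

If $d=1$, the action is proper and cocompact, so $\Gamma_\phi$ is quasi-isometric to the unimodular group $G$.

If $d\geq2$, the Bass--Serre tree of $\Gamma_\phi$ is $T_d$, and $t$ raises both $h$ and $\delta_G$ by $\log d$. So $\Gamma_\phi$ acts isometrically on $X(G,d)$. The action on the tree is transitive on vertices, and the stabilizer $\Lambda$ of a vertex acts properly and cocompactly on the fiber over it. Hence $\Gamma_\phi$ is quasi-isometric to $X(G,d)$.

The total compactly supported cohomology of $G$ is one dimensional, while that of $X(G,d)\approx K\times T_d$ is infinite dimensional for $d\geq 2$. So a group with $d_\phi=1$ is not quasi-isometric to one with $d_\psi\geq2$. If both indices are $1$, Theorem \ref{modular}(1) gives the result. If both are at least $2$, Theorem \ref{tree} does. \qed

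\section{The cocycle of a quasi-isometry}\label{cocycle}

We begin the proof of Theorem \ref{main}. Let $F:G\to H$ be height-respecting, and use $\ell$ to identify $W_G$ and $W_H$ with a single space $W$.

The group $H$ is contractible and homogeneous, and $G$ has bounded geometry. So we may take $F$ to be uniformly continuous. Let $\sigma:W\to H$ be a continuous section of $\pi_H$. Replacing $F(g)$ by $F(g)\sigma(\pi_G(g)-\pi_HF(g))$ is a bounded change, and arranges that $\pi_HF=\pi_G$.

Let $\mathcal X$ be the closure, for locally uniform convergence, of the set of maps
$$k\mapsto F(g)^{-1}F(gk),\qquad g\in G.$$
By the Arzel\`a--Ascoli theorem $\mathcal X$ is compact and metrizable. Its elements are quasi-isometries with common constants. The group $G$ acts continuously on the right by $(xg)(k)=x(g)^{-1}x(gk)$. Since $G$ is amenable, there is an ergodic invariant probability measure $\mu$ on $\mathcal X$.

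Put $c(g,x)=x(g)$. Then
\begin{equation}\label{coc}
c(gk,x)=c(g,x)\,c(k,xg),\qquad \pi_H(c(g,x))=\pi_G(g).
\end{equation}
A \emph{gauge} is a bounded Borel map $u:\mathcal X\to N_H$. It transforms $c$ into
$$c^u(g,x)=u(x)^{-1}c(g,x)\,u(xg).$$
The following properties hold for $c$ and for all its gauge transforms:
\begin{itemize}
\item the identities \eqref{coc} hold everywhere;
\item $c$ is bounded on $C\times\mathcal X$ for each compact $C\subset G$;
\item $g\mapsto c(g,\cdot)$ is continuous in measure;
\item each $c(\cdot,x)$ is a quasi-isometry $G\to H$.
\end{itemize}
Other identities involving $x$ are understood to hold for almost every $x$, for each value of the group variables.

\begin{definition}
Let $A\subset N_H$ be a connected normal subgroup of $H$. The cocycle $c$ is \emph{algebraic modulo $A$} if for each $g$ the coset $c(g,x)A$ is almost everywhere independent of $x$.
\end{definition}

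In that case the constant value is a measurable, hence continuous, homomorphism $G\to H/A$. By \eqref{coc}, $c$ is algebraic modulo $N_H$.

\emph{From now on $A$ has the least dimension among the subgroups modulo which some gauge transform of $c$ is algebraic, and we replace $c$ by that transform.} Let $\Phi:G\to H/A$ be the resulting homomorphism, and put $B_0=\ker\Phi$. We will replace $c$ again only by transforms under gauges with values in $A$. These do not change $\Phi$.

\begin{definition}\label{preserved}
Let $B\subset B_0$ and $I\subset A$ be connected normal subgroups of $G$ and $H$ respectively. The pair $(B,I)$ is \emph{preserved} by $c$ if
\begin{enumerate}
\item[(P1)] for each $b\in B$ we have $c(b,x)\in I$ for almost every $x$;
\item[(P2)] for almost every $x$, the set $c(B,x)$ is at finite Hausdorff distance from $I$.
\end{enumerate}
\end{definition}

Since $I$ is normal, (P2) does not depend on the gauge. It implies that for almost every $x$ the restriction of $c(\cdot,x)$ to $B$ is at bounded distance from a coarse equivalence $B\to I$. This coarse equivalence is a quasi-isometry for the intrinsic metrics of $B$ and $I$.

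\begin{lemma}\label{start}
The homomorphism $\Phi$ is onto, $B_0$ is a connected subgroup of $N_G$, and $(B_0,A)$ is preserved.
\end{lemma}

\begin{proof}
By Fubini's theorem, for almost every $x$ we have $c(g,x)A=\Phi(g)$ for almost every $g$. By local boundedness, for such an $x$ the map $g\mapsto c(g,x)A$ is at bounded distance from $\Phi$. Since $c(\cdot,x)$ is coarsely onto, $\Phi(G)$ is cocompact, and so it is all of $H/A$. The kernel is connected because $H/A$ is simply connected. It lies in $N_G$ by \eqref{coc}.

Property (P1) is clear, and $c(B_0,x)$ lies in a bounded neighborhood of $A$. Conversely, let $y\in A$ and choose $g$ with $c(g,x)$ at bounded distance from $y$. Then $\Phi(g)$ is bounded, so $g$ is at bounded distance from $B_0$. This proves (P2).
\end{proof}

\section{Means along the fibers}\label{means}

Fix a preserved pair $(B,I)$ and put $M=\mathfrak i/\mathfrak i^2$. Let $\rho$ be the adjoint action of $H$ on $M$, and $\tau$ the adjoint action of $G$ on $\mathfrak b/\mathfrak b^2$. All the operators $\rho(y)$ and $\tau(g)$ have positive real eigenvalues.

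For $b\in B$ let $\alpha(b,x)\in M$ be the image of $c(b,x)\in I$. This is an additive cocycle:
$$\alpha(bb',x)=\alpha(b,x)+\alpha(b',xb).$$
Let $\mathbb E_B$ be conditional expectation onto the $B$-invariant functions. The map $b\mapsto\mathbb E_B\,\alpha(b,\cdot)$ is a continuous homomorphism into a vector space. So there is a bounded $B$-invariant function
$$m:\mathcal X\to\Hom(\mathfrak b/\mathfrak b^2,M)\qquad\text{with}\qquad(\mathbb E_B\,\alpha(b,\cdot))(x)=m(x)\bar b.$$
Put
$$\alpha_0(b,x)=\alpha(b,x)-m(x)\bar b.$$
Each coordinate of $\alpha_0$ is a cocycle with values in the orthogonal complement of the $B$-invariant functions in $L^2(\mu)$. Therefore it satisfies \eqref{sublinear}.

\begin{lemma}\label{bijective}
The map $m(x)$ is bijective for almost every $x$.
\end{lemma}

\begin{proof}
Fix $X\in\mathfrak b$. By Birkhoff's theorem, $\alpha(\exp nX,x)/n$ converges almost everywhere. By \eqref{sublinear}, the limit is $m(x)\bar X$. The sequence $c(\exp nX,x)$ in $I$ has bounded increments, so Lemma \ref{drift} gives
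$$\limsup_{n\to\infty}\frac{d_I(1,c(\exp nX,x))}{n}\leq|m(x)\bar X|.$$
On the other hand $d_B(1,\exp nX)\geq n|\bar X|$. By (P2), the left side is therefore at least $\kappa(x)|\bar X|$, where $\kappa(x)>0$ does not depend on $X$.

For almost every $x$ these inequalities hold for a countable dense set of $X$. Hence $m(x)$ is injective. The groups $B$ and $I$ are quasi-isometric, so their abelianizations have equal dimension by Theorem \ref{pansu}.
\end{proof}

\begin{lemma}\label{equivariance}
For each $g\in G$ there is a bounded measurable $j_g:\mathcal X\to M$ such that, for all $b\in B$,
\begin{equation}\label{conj}
\rho(c(g,x))\,\alpha(b,xg)=\alpha(gbg^{-1},x)+j_g(xgbg^{-1})-j_g(x).
\end{equation}
Moreover
\begin{equation}\label{equiv}
\rho(c(g,x))\,m(xg)=m(x)\,\tau(g).
\end{equation}
\end{lemma}

\begin{proof}
Put $b'=gbg^{-1}$. Expanding $c(gb,x)=c(b'g,x)$ gives
$$c(g,x)\,c(b,xg)=c(b',x)\,c(g,xb').$$
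By (P1) and normality, the coset $c(g,x)I$ is a $B$-invariant function of $x$. Using a continuous section of $H\to H/I$, write $c(g,x)=j(x)s(x)$, where $j(x)\in I$, both factors are bounded, and $s$ is $B$-invariant. Then
$$j(x)\cdot s(x)c(b,xg)s(x)^{-1}=c(b',x)\,j(xb').$$
Project to $M$. Since $I$ acts trivially on $M$, we have $\rho(s(x))=\rho(c(g,x))$. This gives \eqref{conj}, with $j_g$ the projection of $j$.

Now apply $\mathbb E_B$ to \eqref{conj}. The factor $\rho(c(g,x))$ is $B$-invariant, and $\mathbb E_B$ commutes with translation by $g$ because $B$ is normal. The terms involving $j_g$ cancel, and we obtain \eqref{equiv}.
\end{proof}

The next proposition is the only place where the minimality of $A$ is used.

\begin{proposition}\label{central}
The group $A$ acts trivially on $M$, so that $\rho$ factors through $H/A$. The function $m$ is almost everywhere constant, and $\rho(\Phi(g))=m\,\tau(g)\,m^{-1}$ for all $g\in G$. In particular,
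$$[\mathfrak a,\mathfrak i]\subset\mathfrak i^2\qquad\text{and}\qquad[\mathfrak b_0,\mathfrak b]\subset\mathfrak b^2.$$
\end{proposition}

\begin{proof}
Choose any linear identification of $\mathfrak b/\mathfrak b^2$ with $M$, so that $m(x)$ and $\tau(g)$ lie in $\GL(M)$. The group $U=\rho(A)$ is connected and unipotent, hence algebraic, and it is normal in $\rho(H)$.

By Chevalley's theorem, $U$ is the stabilizer of a line in a rational representation $E$ of $\GL(M)$. Being unipotent, it is the stabilizer of a vector $v$ spanning that line. Let $E_0\subset E$ be the space of $U$-fixed vectors. It is invariant under $\rho(H)$, and $H$ acts on it through $H/A$. Define
$$f(x)=m(x)^{-1}|_{E_0}\in\Hom(E_0,E).$$
By \eqref{equiv},
$$f(xg)=\tau(g)^{-1}f(x)\,\Phi(g).$$
For fixed $g$, the right side is obtained from $f(x)$ by a linear map whose eigenvalues are real and positive. By Lemma \ref{recurrence}, $f$ is $G$-invariant. By ergodicity it is constant. In particular $m(x)^{-1}v$ is constant, so $m(x)\in Um_0$ for a fixed $m_0$.

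The unipotent matrices $m(x)m_0^{-1}$ are bounded. So are their logarithms, since the logarithm is a polynomial on unipotent matrices. Using a linear right inverse of $\mathfrak a\to\mathfrak u$, we find a gauge $u:\mathcal X\to A$ with $m(x)=\rho(u(x))m_0$. Then \eqref{equiv} becomes
$$\rho(c^u(g,x))=m_0\,\tau(g)\,m_0^{-1}.$$
Thus both $\rho(c^u(g,x))$ and $c^u(g,x)A$ are independent of $x$. This says that $c^u$ is algebraic modulo
$$A_1=A\cap\ker\rho.$$
The group $A_1$ is normal in $H$. It is connected, being the kernel of a unipotent representation of $A$. By minimality $A_1=A$.

Hence $U$ is trivial and $m=m_0$. Now \eqref{equiv} reads $\rho(\Phi(g))m=m\tau(g)$. Taking $g\in B_0$ shows that $B_0$ acts trivially on $\mathfrak b/\mathfrak b^2$.
\end{proof}

\section{Descent}\label{descent}

We keep the notation of Section \ref{means}, and abbreviate $\rho(\Phi(g))$ to $\rho_g$. By Proposition \ref{central}, equation \eqref{conj} remains true with $\alpha_0$ in place of $\alpha$:
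\begin{equation}\label{conj0}
\rho_g\,\alpha_0(b,xg)=\alpha_0(gbg^{-1},x)+j_g(xgbg^{-1})-j_g(x).
\end{equation}
For a function $w$ on $\mathcal X$ write $\partial w(b,x)=w(xb)-w(x)$. Let
$$\Xi=\{\xi\in M^*:\ \xi\circ\alpha_0=\partial w\text{ on }B\text{ for some }w\in L^\infty(\mu)\}.$$
This is a linear subspace. It is invariant under the maps $\xi\mapsto\xi\circ\rho_g$. Indeed, if $\xi\alpha_0=\partial w$, then \eqref{conj0} shows that $\xi\rho_g\alpha_0=\partial w'$, where $w'(x)=(w+\xi j_g)(xg^{-1})$.

\begin{lemma}\label{top}
If $I\not\subset Z_H$, then $\Xi\neq0$.
\end{lemma}

\begin{proof}
By \eqref{hyper} and the surjectivity of $\Phi$, some $\rho_g$ is not unipotent. Replacing $g$ by $g^{-1}$ if necessary, we may assume that its largest eigenvalue $\lambda$ exceeds $1$. By Proposition \ref{central}, $\lambda$ is also the largest eigenvalue of $\tau(g)$. Choose $\xi\neq0$ with $\xi\rho_g=\lambda\xi$, and put $\beta=\xi\alpha_0$. We show that $\xi\in\Xi$.

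\emph{Step 1: making the cocycle self-similar.}
Define an operator $T$ on functions and on cocycles by
$$Tw(x)=\lambda^{-1}w(xg^{-1}),\qquad T\beta(b,x)=\lambda^{-1}\beta(gbg^{-1},xg^{-1}).$$
Then $T\partial=\partial T$, and $T$ has norm $\lambda^{-1}<1$ on $L^\infty(\mu)$. Apply $\xi$ to \eqref{conj0} and replace $x$ by $xg^{-1}$. With $p=\xi j_g$, the result is
$$\beta=T\beta+\partial(Tp).$$
The function $w=\sum_{k\geq1}T^kp$ is bounded and satisfies $w-Tw=Tp$. Therefore the cocycle $\beta'=\beta-\partial w$ satisfies $T\beta'=\beta'$.

\emph{Step 2: the self-similar cocycle vanishes.}
Put $q(b)=\|\beta'(b,\cdot)\|_{L^2(\mu)}$. This function satisfies the hypotheses of Lemma \ref{mautner}. By Step 1 and \eqref{sublinear},
\begin{equation}\label{scaling}
q(gbg^{-1})=\lambda\,q(b),\qquad q(\exp tX)=o(|t|)\quad(X\in\mathfrak b).
\end{equation}
Let $L$ be the identity component of $\{q=0\}$. It is normal in $B$ by Lemma \ref{mautner}, and $g$ normalizes it by \eqref{scaling}. So $q$ descends to $B/L$, where \eqref{scaling} still holds.

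Suppose $L\neq B$. The abelianization of $\mathfrak b/\mathfrak l$ is a nonzero quotient of $\mathfrak b/\mathfrak b^2$. Hence $\Ad(g)$ has an eigenvalue $\nu$ on $\mathfrak b/\mathfrak l$ with $0<\nu\leq\lambda$. Let $X\in\mathfrak b/\mathfrak l$ be an eigenvector for $\nu$. For $s\in\R$ and $k\geq1$,
$$q(\exp sX)=\lambda^{-k}q(\exp(s\nu^kX)).$$
The right side tends to $0$ as $k\to\infty$. If $\nu\leq1$ this follows from the continuity of $q$. If $1<\nu\leq\lambda$ it follows from the second part of \eqref{scaling}. So $q$ vanishes on the one-parameter group generated by any lift of $X$. That lift then lies in $\mathfrak l$, which contradicts $X\neq0$.

Thus $L=B$. Hence $\beta=\partial w$ and $\xi\in\Xi$.
\end{proof}

\begin{proposition}\label{step}
Suppose $(B,I)$ is preserved and $I\not\subset Z_H$. After a change of gauge with values in $A$, there is a preserved pair $(B_1,I_1)$ in which $B_1\subset B$ and $I_1\subset I$ have codimension one.
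\end{proposition}

\begin{proof}
The connected solvable group $\{\rho_g\}=\rho(H)$ acts on $\Xi\neq0$ with real eigenvalues. By Lie's theorem it has a common eigenvector $\xi\in\Xi$. This need not be the covector found in Lemma \ref{top}.

Regard $\xi$ as a homomorphism $I\to\R$, and $\chi=\xi\circ m$ as a homomorphism $B\to\R$. Both are nonzero. Let $I_1$ and $B_1$ be their kernels. They are connected of codimension one. The group $I_1$ is normal in $H$ by the choice of $\xi$, and $B_1$ is normal in $G$ by Proposition \ref{central}.

Write $\xi\alpha_0=\partial w$ with $w$ bounded and Borel. Choose $Y\in\mathfrak i$ with $\xi(\exp Y)=1$, and put $u(x)=\exp(-w(x)Y)$. For $b\in B$ we have $c^u(b,x)\in I$ and
\begin{equation}\label{linear}
\xi(c^u(b,x))=w(x)+\big(\chi(b)+\partial w(b,x)\big)-w(xb)=\chi(b).
\end{equation}
This gives (P1) for $(B_1,I_1)$.

It remains to check (P2). Fix $x$ for which (P2) holds for $(B,I)$ and \eqref{linear} holds for almost every $b\in B$. Call such elements $b$ good. They are dense in $B$.

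Each point of $B_1$ is near a good $b$ with $\chi(b)$ bounded. Then $c^u(b,x)$ is at bounded distance from $I_1$. Conversely, each $y\in I_1$ is at bounded distance from $c^u(b,x)$ for some good $b$. Then $y^{-1}c^u(b,x)$ is a bounded element of $I$, so $\chi(b)$ is bounded by \eqref{linear}. Hence $b$ is at bounded distance from $B_1$. All these bounds are independent of the point chosen, which proves (P2).
\end{proof}

\section{Completing the proof of Theorem \ref{main}}\label{finish}

\begin{proposition}\label{commutators}
We have $\mathfrak a^2\subset\mathfrak z_H^2$ and $\mathfrak b_0^2\subset\mathfrak z_G^2$.
\end{proposition}

\begin{proof}
Start with the preserved pair $(B_0,I_0)=(B_0,A)$ of Lemma \ref{start}, and apply Proposition \ref{step} as long as possible. We obtain pairs
$$(B_0,I_0)\supset(B_1,I_1)\supset\dots\supset(B_k,I_k),$$
each preserved in a suitable gauge and each of codimension one in its predecessor, with $I_k\subset Z_H$. By \eqref{hyper} and Proposition \ref{central}, $G$ acts unipotently on $\mathfrak b_k/\mathfrak b_k^2$. So $B_k\subset Z_G$ as well.

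Since $\mathfrak i_{j+1}$ has codimension one in $\mathfrak i_j$, we have $\mathfrak i_j^2=[\mathfrak i_j,\mathfrak i_{j+1}]$. Proposition \ref{central}, applied to $(B_{j+1},I_{j+1})$, gives
$$\mathfrak i_j^2\subset[\mathfrak a,\mathfrak i_{j+1}]\subset\mathfrak i_{j+1}^2.$$
Hence $\mathfrak a^2=\mathfrak i_k^2\subset\mathfrak z_H^2$. In the same way $\mathfrak b_j^2\subset[\mathfrak b_0,\mathfrak b_{j+1}]\subset\mathfrak b_{j+1}^2$, so $\mathfrak b_0^2=\mathfrak b_k^2\subset\mathfrak z_G^2$.
\end{proof}

\begin{proposition}\label{average}
There is an isomorphism $G/B_0^2\to H/A^2$.
\end{proposition}

\begin{proof}
Use the notation of Section \ref{means} for the pair $(B_0,A)$, so that $M=A/A^2$. Choose a continuous section $\sigma:H/A\to H/A^2$ with $\sigma(1)=1$. In $H/A^2$ write
$$c(g,x)=v(g,x)\,\sigma(\Phi(g)),\qquad v(g,x)\in M.$$
For each $g$ the function $v(g,\cdot)$ is essentially bounded. The cocycle identity becomes
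$$v(gk,x)=v(g,x)+\rho_g\,v(k,xg)+\varepsilon(g,k),$$
where $\varepsilon(g,k)=\sigma(\Phi(g))\sigma(\Phi(k))\sigma(\Phi(gk))^{-1}\in M$ does not depend on $x$. Since $\mu$ is invariant, the mean $\bar v(g)=\int v(g,x)\,d\mu(x)$ satisfies the same identity. Therefore
$$\Psi(g)=\bar v(g)\,\sigma(\Phi(g))$$
is a continuous homomorphism $G\to H/A^2$ that lifts $\Phi$.

For $b\in B_0$ we have $\Psi(b)=m\bar b$. By Lemma \ref{bijective} and Proposition \ref{central}, $\Psi$ induces a bijection $B_0/B_0^2\to A/A^2$. By Lemma \ref{start} it also induces a bijection $G/B_0\to H/A$. So $\Psi$ is onto with kernel $B_0^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{commutators}, $\mathfrak b_0^2\subset\mathfrak z_G$. So the hypercenter of $\mathfrak g/\mathfrak b_0^2$ is $\mathfrak z_G/\mathfrak b_0^2$, and its commutator subalgebra is $\mathfrak z_G^2/\mathfrak b_0^2$. The same holds for $\mathfrak h/\mathfrak a^2$. The isomorphism of Proposition \ref{average} therefore carries $\mathfrak z_G^2/\mathfrak b_0^2$ onto $\mathfrak z_H^2/\mathfrak a^2$. Passing to quotients gives
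$$G/[Z_G,Z_G]\cong H/[Z_H,Z_H].$$

If $Z_G$ is abelian, then $B_0^2=1$. The nilpotent group $A$ is quasi-isometric to the abelian group $B_0$ by (P2), so it is abelian by Theorem \ref{pansu}. Proposition \ref{average} then gives $G\cong H$.
\end{proof}

\appendix

\section{A family of nilpotent-by-cyclic groups}\label{examples}

For $r\in\Q$ let $\mathfrak n_r$ be the classical filiform Lie algebra with basis $X_1,\dots,X_7$ and nonzero brackets
$$[X_1,X_i]=X_{i+1}\quad(2\leq i\leq6),\qquad[X_2,X_3]=X_5,\qquad[X_2,X_4]=X_6,$$
$$[X_2,X_5]=rX_7,\qquad[X_3,X_4]=(1-r)X_7.$$
It is graded by giving $X_i$ degree $i$. The Jacobi identity therefore needs checking only on $(X_1,X_2,X_3)$ and $(X_1,X_2,X_4)$, where it is immediate. In the graded algebra of the lower central series only the brackets with $X_1$ survive. So the associated Carnot algebra does not depend on $r$.

The elements $\exp X_i$ generate a lattice $\Lambda_r$ in $N_r$. The automorphism $X_i\mapsto2^iX_i$ maps $\Lambda_r$ into itself. Let $\phi_r$ be the endomorphism of $\Lambda_r\times\Z^2$ given by this automorphism on the first factor and by $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ on the second. All the $\phi_r$ have index $2^{28}$ and the same Jordan form. They have both expanding and contracting directions. Their Lie models have trivial center.

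Suppose $G_{\phi_r}\cong G_{\phi_{r'}}$. The line spanned by the derivation $D$ is a Cartan subalgebra, and Cartan subalgebras of a solvable Lie algebra are conjugate. So we may assume that the isomorphism preserves this line. It preserves the trace of the adjoint action, so it fixes $D$. The eigenvalues of $D$ are distinct, and hence the isomorphism has the form $X_i\mapsto a_iX_i$ on $\mathfrak n_r$.

The brackets with $X_1$ give $a_i=a_1^{i-2}a_2$ for $i\geq2$. The bracket $[X_2,X_3]=X_5$ then gives $a_2=a_1^2$. Thus $a_i=a_1^i$ for all $i$, and the bracket $[X_2,X_5]=rX_7$ forces $r=r'$. By Theorem \ref{hnn}, the finitely presented groups $\Gamma_{\phi_r}$, $r\in\Q$, are pairwise not quasi-isometric.

\end{document}
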